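\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{question}{Question}
\newtheorem{remark}{Remark}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\tr}{tr}

\title[Bellman equations with random data]{Bellman equations with random data:\\ corners of the effective operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study concave uniformly elliptic operators $F(D^2u,x)$ in $\R^n$, $n\geq 2$, whose coefficients are local functions of i.i.d.\ random variables. We prove that at every corner of the effective operator there is a stationary corrector with finite moments of all orders. This includes dimensions $2$, $3$ and $4$, where linear equations in general have none. We use this to show that, for every Hessian and with no differentiability assumption on $F$, the cell problem converges with every exponent below the optimal value $\min(n/2,2)$. For linear equations this exponent was found by Armstrong and Lin. For nonlinear equations, Armstrong and Smart had obtained a small positive exponent.
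\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Caffarelli, Souganidis and Wang \cite{CSW}, the solutions of a uniformly elliptic equation
\begin{align*}
F(D^2u^\epsilon,x/\epsilon,\omega)=f
\end{align*}
with stationary ergodic coefficients converge, as $\epsilon\to0$, to solutions of a deterministic equation $\bar F(D^2u)=f$. The linear case goes back to Papanicolaou and Varadhan \cite{PV} and Yurinski\u{\i} \cite{Y}.

Under mixing assumptions, Caffarelli and Souganidis \cite{CS} found a subalgebraic rate of convergence, and Armstrong and Smart \cite{AS} an algebraic one. For linear equations built from independent variables, Armstrong and Lin \cite{AL} identified the optimal exponent in the cell problem as
\begin{align*}
\kappa=\min(n/2,2),
\end{align*}
and constructed stationary correctors for $n\geq5$. See Guo and Tran \cite{GT} for further results on the lattice. Nonlinear equations in divergence form with a differentiable nonlinearity were treated by Armstrong, Ferguson and Kuusi \cite{AFK}, Fischer and Neukamm \cite{FN} and Clozeau and Gloria \cite{CGl}.

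Our setting is as follows. Let $n\geq2$, and let $\M^\pm$ be the Pucci operators with constants $0<\lambda\leq\Lambda$. For some $\gamma\in(\frac12,1]$ and all symmetric matrices $X,Y$, assume that
\begin{equation}\label{ell}
\begin{gathered}
\M^-(X-Y)\leq F(X,x,\omega)-F(Y,x,\omega)\leq \M^+(X-Y),\qquad |F(0,x,\omega)|\leq\Lambda,\\
|F(X,x,\omega)-F(X,y,\omega)|\leq \Lambda(1+|X|)|x-y|^\gamma .
\end{gathered}
\end{equation}
The environment $\omega=(\omega_z)_{z\in\Z^n}$ is an i.i.d.\ family with law $\PP$. A measurable field $g(x,\omega)$ is \emph{stationary} if $g(x+z,\omega)=g(x,\omega_{z+\cdot})$ for $z\in\Z^n$. As in \cite{AL}, we assume that for some $\rho_0$, which may be taken larger than $10\sqrt n$,
\begin{align}\label{iid}
F \text{ is stationary, and } F(\cdot,x,\omega)\text{ depends only on }\{\omega_z:|z-x|\leq\rho_0\}.
\end{align}
For a symmetric matrix $M$ and a ball $B$, let $v_B^M$ solve the cell problem
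\begin{align}\label{cell}
F(M+D^2v,x,\omega)=\bar F(M)\quad\text{in }B,\qquad v=0\quad\text{on }\partial B.
\end{align}
Then $r^{-2}\sup|v^M_{B_r}|$ is the homogenization error, at $\epsilon=1/r$, of the Dirichlet problem in $B_1$ whose limit is $\frac12x^TMx$. After a rescaling, Theorem 1.2 of \cite{AS} contains the following statement.

\begin{theoremA}[\cite{AS}]
Assume \eqref{ell} and \eqref{iid}. There is $\alpha_0\in(0,1)$ such that
\begin{align*}
\PP\big(\sup|v^M_{B_r(x)}|\geq Cr^{2-\alpha_0}\big)\leq Ce^{-cr},\qquad r\geq1,\ x\in\R^n,
\end{align*}
where $C,c>0$ can be chosen locally uniformly in $M$.
\end{theoremA}

The exponent $\alpha_0$ is small and is not expected to be optimal, see the introduction of \cite{FN}. We determine the optimal exponent for Bellman operators, that is, when
\begin{align}\label{concave}
F(\cdot,x,\omega)\text{ is concave}.
\end{align}
The convex case reduces to this one on replacing $F(X)$ by $-F(-X)$.

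\medskip

A Bellman operator need not be differentiable, and neither need $\bar F$, which is concave and has the same ellipticity constants. Write $A:N=\tr(AN)$ and
\begin{align*}
\partial\bar F(M)=\{A:\ \bar F(M+N)\leq\bar F(M)+A:N\text{ for all }N\}.
\end{align*}
We call $M$ a \emph{corner} if $\partial\bar F(M)$ contains two linearly independent matrices. Equivalently, the level set of $\bar F$ through $M$ has no tangent hyperplane at $M$. For example, $0$ is a corner for $F=\M^-(X+D^2\xi(x,\omega))$ when $\xi$ is a smooth bounded local field.

A \emph{corrector} for $M$ is a random function $\phi\in C^2(\R^n)$, with $D^2\phi$ stationary, such that almost surely
\begin{align*}
F(M+D^2\phi,x,\omega)=\bar F(M)\quad\text{in }\R^n .
\end{align*}
We write $\|Z\|_p=(\E|Z|^p)^{1/p}$ for $p>0$, and $[u]_D=\inf_l\sup_D|u-l|$, where $l$ ranges over affine functions.

Our main theorem says that at a corner the corrector does not fluctuate on large scales.

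\begin{theorem}\label{corner}
Assume \eqref{ell}, \eqref{iid} and \eqref{concave}, and let $M$ be a corner. Then $M$ has a corrector $\phi$ which is itself stationary, with $\|\sup_{B_r}|\phi|\|_p<\infty$ for all $r,p<\infty$. It is unique up to a deterministic constant.
\end{theorem}

Together with a separate argument for the remaining matrices, this gives the optimal exponent everywhere.

\begin{theorem}\label{rate}
Assume \eqref{ell}, \eqref{iid} and \eqref{concave}. Every symmetric matrix $M$ has a corrector $\phi$ such that, for all $\delta>0$, $p<\infty$ and $r\geq1$,
\begin{align}\label{rate eq}
r^{-2}\big\|[\phi]_{B_r}\big\|_p+r^{-2}\big\|\sup|v^M_{B_r}|\big\|_p\leq Cr^{-\kappa+\delta}.
\end{align}
If $M$ is a corner, $\kappa$ can be replaced by $2$. The constant $C$ depends on $M$, $\delta$, $p$ and the law of $F$.
\end{theorem}

\begin{remark}
The exponent $\kappa$ cannot be increased. Take $F=\tr X+\sum_z\omega_z\zeta(x-z)$ with random signs $\omega_z$ and a bump function $\zeta\geq0$. Green's formula shows that $v^0_{B_r}(0)$ has variance at least $cr^{4-2\kappa}$.
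\end{remark}

\begin{remark}
The estimates in \cite{AL} are stated for the bounded solution of $\epsilon^2w=F(M+D^2w,x,\omega)$. By \eqref{rate eq} and \eqref{massive} below, $\|\epsilon^2w(0)-\bar F(M)\|_p\leq C\epsilon^{\kappa-\delta}$. In the linear case \cite{AL} is more precise, since it loses at most a logarithm.
\end{remark}

The last theorem shows that a random source removes all corners, and that the dependence of $C$ on $M$ in \eqref{rate eq} cannot be avoided when $n\geq3$.

\begin{theorem}\label{examples}
(i) Let $F=F_0(X,x)+\sum_z\omega_z\zeta(x-z)$, where $F_0$ is deterministic, $\Z^n$-periodic and satisfies \eqref{ell} and \eqref{concave}, the function $\zeta\in C_c^\infty$ is nonnegative and not zero, and $\omega_0$ is real, bounded and not constant. Then every level set of $\bar F$ is a $C^1$ hypersurface.

(ii) For every $\sigma>1$ there are an operator satisfying \eqref{ell}, \eqref{iid} and \eqref{concave}, matrices $M_k\to0$ and radii $r_k\to\infty$ such that $r_k^{\sigma-2}\,\E\sup|v^{M_k}_{B_{r_k}}|\to\infty$.
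\end{theorem}

\begin{question}
Does Theorem \ref{corner} hold when \eqref{iid} is weakened to stationarity and a finite range of dependence? Does \eqref{rate eq} hold without concavity?
\end{question}

Optimal estimates are usually obtained by resampling one variable and measuring the response with the Green's function of the linearized equation \cite{GO,AL,FN}. At a corner this breaks down. On large scales the response solves a nonlinear equation of Pucci type, whose fundamental solution can grow almost linearly. Theorem \ref{examples}(ii) is built on this growth.

We use instead an idea from the Liouville theorem of Li and Lu \cite{LL} for the Monge-Amp\`ere equation with bounded periodic data, which extends work of Caffarelli and Li \cite{CL} and was carried further in \cite{JLTT}. By concavity, the difference of two solutions is a subsolution of the equation linearized at one of them, and a supersolution of the equation linearized at the other. One blows the difference down, and the Harnack inequality takes the place of bounds on second derivatives.

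We apply this to the correctors of two environments which differ at finitely many sites. Since both environments are typical, every blow-down of the difference solves $A:D^2H=0$ for \emph{all} $A\in\partial\bar F(M)$. At a corner this system is overdetermined, and the difference has to decay faster than any power. It must then vanish somewhere on every sphere around the modified sites, and the Harnack inequality turns this qualitative fact into an estimate with universal constants.

We also use Evans's perturbed test functions \cite{Ev}, the compactness method of Avellaneda and Lin \cite{AvL}, and P\'olya peaks \cite{Ed}. Theorem \ref{examples}(i) is reminiscent of the rounding of phase transitions by disorder, proved by Aizenman and Wehr \cite{AW}.

\medskip

Section 2 collects the elliptic estimates that we need and constructs a corrector with a crude growth bound. Theorems \ref{corner}, \ref{rate} and \ref{examples} are proved in Sections 3, 4 and 5.

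\section{Preliminary}

Let $S(D)$ be the class of $h\in C^2(D)$ with $\M^-(D^2h)\leq0\leq\M^+(D^2h)$. It contains the difference of any two solutions of the same equation, and it is stable under multiplication by constants and addition of affine functions. The next two theorems can be found in \cite{CC}, Chapters 3, 4, 6, 8 and Section 7.1. The second is Caffarelli's form of an estimate of Lin \cite{Lin}. The constants $C$ and $\beta,\nu\in(0,1)$ depend only on $n,\lambda,\Lambda$, and $f\geq0$ is bounded and continuous.

\begin{theoremB}[\cite{CC}]
(1) (ABP estimate) If $\M^+(D^2h)\geq-f$ in $B_R$, then $\sup_{B_R}h\leq\sup_{\partial B_R}h+CR\|f\|_{L^n(B_R)}$.

(2) (Harnack inequalities) Let $h\geq0$ be a viscosity solution of $\M^-(D^2h)\leq0$ in $B_{2R}$. Then $\inf_{B}h\leq Ch(0)$ for every ball $B\subset B_R$ of radius $R/4$. If $h\in S(B_{2R})$, then $\sup_{B_R}h\leq C\inf_{B_R}h$.

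(3) (H\"older estimate) If $\M^+(D^2h)\geq-f$ and $\M^-(D^2h)\leq f$ in $B_R$, then $\osc_{B_{\mu R}}h\leq C\mu^\beta(\sup_{B_R}|h|+R^2\sup f)$ for $0<\mu\leq1$.

(4) Under \eqref{ell} and \eqref{concave}, a viscosity solution of $F(D^2u,x,\omega)=g$ with $g$ locally H\"older has locally H\"older second derivatives.
\end{theoremB}

\begin{theoremC}[\cite{CC}]
If $\M^+(D^2h)\geq-f$ and $\M^-(D^2h)\leq f$ in $B_{4R}$, then for $0<r\leq R$,
\begin{align*}
\fint_{B_R}\big(r^{-2}[h]_{B_r(x)}\big)^\nu dx\leq C\Big(R^{-2}[h]_{B_{4R}}+\Big(\fint_{B_{4R}}f^n\Big)^{1/n}\Big)^\nu .
\end{align*}
\end{theoremC}

Let $a<b$ and $\theta(i)=\max(2^{ai},2^{bi})$. An index $j$ is an \emph{$(a,b)$-peak} of a nonnegative sequence $(e_i)_{i\geq0}$ if $e_j>0$ and $e_i\leq\theta(i-j)e_j$ for all $i\geq0$.

\begin{lemm}\label{peak}
If $e_i=o(2^{bi})$ and there is no $(a,b)$-peak larger than $j_*$, then $e_J\leq\max_{j\leq j_*}2^{a(J-j)}e_j$ for all $J\geq j_*$.
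\end{lemm}

\begin{proof}
Suppose $e_J>0$, and let $j$ maximize $e_j/\theta(j-J)$. Since $\theta(i-J)\leq\theta(i-j)\theta(j-J)$, the index $j$ is a peak. Hence $j\leq j_*\leq J$, and $e_J\leq e_j/\theta(j-J)=2^{a(J-j)}e_j$.
\end{proof}

\begin{lemm}\label{two}
Let $A_1,A_2$ be linearly independent positive definite matrices, and let $H$ solve $A_1:D^2H=A_2:D^2H=0$ in $D$.

(1) If $D=\R^n\setminus\{0\}$ and $|H|\leq C(|x|^{-m}+|x|^b)$ with $m>0$ and $b<2$, then $H$ is affine.

(2) If $D=\{|x|>1\}$ and $H$ is bounded, then $H$ is constant.
\end{lemm}

\begin{proof}
(1) Extend $H$ to a real distribution on $\R^n$, and let $q_i(y)=y^TA_iy$. Then $q_i(\partial)H=Q_i(\partial)\delta_0$ for real polynomials $Q_i$, so $q_2Q_1=q_1Q_2$. The form $q_1$ is irreducible over $\R$ and does not divide $q_2$. Hence $Q_1=q_1Q$. Now $H-Q(\partial)\delta_0$ is an entire subquadratic solution of $A_1:D^2u=0$, so it is affine.

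(2) Near infinity, $H$ is a constant $c$ plus a convergent series of homogeneous solutions of the first equation, of negative degrees. If the first nonzero term has degree $-d$, it is the limit of $R^d(H(Rx)-c)$ as $R\to\infty$. It therefore solves both equations, which contradicts (1). So $H=c$ near infinity, and in all of $D$ by analyticity.
\end{proof}

From now on \eqref{ell}, \eqref{iid} and \eqref{concave} are assumed, and $\alpha=\alpha_0/2$. When using stationarity, we compare arbitrary balls with balls centered on $\Z^n$ by doubling the radius.

\begin{lemm}\label{exist}
Every $M$ has a corrector $\phi_M$ with $\|[\phi_M]_{B_r}\|_\nu\leq Cr^{2-\alpha}$ for $r\geq1$. Almost surely, $\phi_M=o(|x|^b)$ at infinity for every $b>2-\alpha$.
\end{lemm}

\begin{proof}
For $T\geq1$, let $w_T$ be the unique bounded solution of $w=T(F(M+D^2w,x,\omega)-\bar F(M))$. It is stationary and $|w_T|\leq CT$. For $R\geq\sqrt T$, compare it in $B_R$ with
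\begin{align*}
v^M_{B_R}\pm\Big(\sup|v^M_{B_R}|+CTe^{-cR/\sqrt T}\sum_i\cosh\big(c\sqrt{n/T}\,x_i\big)\Big),
\end{align*}
where $c$ is small. This gives
\begin{align}\label{massive}
\sup_{B_{\sqrt T}}|w_T|\leq2\sup|v^M_{B_R}|+CTe^{-cR/\sqrt T}.
\end{align}
By Theorem A with $R=\sqrt T(1+\log T)^2$, the left side has $L^n(\PP)$ norm at most $CT^{1-\alpha/2}$.

Apply Theorem C to $w_{4T}-w_T$ with $f=(|w_{4T}|+|w_T|)/T$, take expectations, and let the outer radius tend to infinity. We obtain
\begin{align*}
\E[w_{4T}-w_T]_{B_r}^\nu\leq C(r^2T^{-\alpha/2})^\nu,\qquad r\geq1 .
\end{align*}
Thus, modulo affine functions, $w_{4^j}$ converges locally uniformly almost surely. Also $4^{-j}w_{4^j}\to0$ locally uniformly, so the limit is a corrector by Theorem B(4). Summing from the first $j$ with $4^j\geq r^2$ gives the moment bound. The last assertion follows from the Borel-Cantelli lemma along dyadic radii.
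\end{proof}

We record one fact about means. Suppose that $\psi$ is continuous, stationary modulo affine functions, and $\E[\psi]_{B_r}=o(r^2)$. Normalize it to vanish at $0$ and at the coordinate unit vectors. Then the distribution $D^2\E\psi$ is periodic, so $\E\psi$ is a quadratic polynomial plus a periodic function. The growth bound removes the quadratic terms, and
\begin{align}\label{mean}
\E\psi=\text{affine}+\pi,\qquad\pi\text{ periodic with mean zero},\qquad\sup|\pi|\leq C\,\E[\psi]_{B_{\rho_0}}.
\end{align}
We fix an even mollifier $\zeta\in C_c^\infty(B_1)$ and put $\zeta_R=R^{-n}\zeta(\cdot/R)$. Summing over unit cubes shows that $|D^i\zeta_R*\pi|\leq CR^{-i-1}\sup|\pi|$ for $R\geq1$ and $i\leq2$.

\section{Proof of Theorem \ref{corner}}

Replacing $F$ by $F(M+\cdot)-\bar F(M)$, we assume in this section and the next that $M=0$ and $\bar F(0)=0$. A \emph{solution} means a solution of $F(D^2u,x,\omega)=0$. Let $\phi=\phi_0$ be given by Lemma \ref{exist}, let $\A=\partial\bar F(0)$, and put
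\begin{align*}
P(N)=\min_{A\in\A}A:N=\sup_{t>0}\frac{\bar F(tN)}t,\qquad F_t(X,x)=\frac1tF(D^2\phi(x)+tX,x,\omega).
\end{align*}
The operator $F_t$ is concave, uniformly elliptic and stationary. It vanishes at $X=0$, so it increases as $t$ decreases. For a stationary field $G$, put $\|G\|_*^n=\E\int_{[0,1]^n}|G|^n$.

We begin with barriers that work for all $t$ at once.

\begin{lemm}\label{barrier}
For every $N$ and $\eta>0$ there are a constant $C_0$ and a bounded continuous stationary field $G\geq0$ with $\|G\|_*\leq\eta$ such that the following holds almost surely. For every $t>0$ there is $\chi\in C^2(\R^n)$ with
\begin{align*}
|\chi|\leq C_0,\qquad F_t(N+D^2\chi,x)\leq P(N)+G .
\end{align*}
\end{lemm}

\begin{proof}
Let $\chi_{T,t}$ be the unique bounded solution of $\chi=TF_t(N+D^2\chi,x)$. It is a limit of solutions in balls, with the constants $\pm CT|N|$ as barriers. The fields $g_{T,t}=\chi_{T,t}/T$ are stationary and uniformly bounded. By the maximum principle they increase to a limit $g_T$ as $t\downarrow0$. By the H\"older estimate,
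\begin{align}\label{slow}
|g_T(x)-g_T(y)|\leq C(|x-y|/\sqrt T)^\beta.
\end{align}
It suffices to prove that $\|g_T-P(N)\|_*\to0$ as $T\to\infty$. We can then take $G=(g_T-P(N))_+$ and $\chi=\chi_{T,t}$ for one large $T$.

For fixed $t$, the function $\hat\chi=(\phi_{tN}-\phi)/t$ is almost surely subquadratic and solves $F_t(N+D^2\hat\chi,x)=c_t:=\bar F(tN)/t$. Let $\tau>0$. At a minimum point of $\chi_{T,t}-\hat\chi+\tau|x|^2$ we have $g_{T,t}\geq c_t-C\tau$. Hence
\begin{align*}
\chi_{T,t}(x)-\hat\chi(x)+\tau|x|^2\geq T(c_t-C\tau)+\min_y\big(\tau|y|^2-\hat\chi(y)\big).
\end{align*}
Divide by $T$ and let $T\to\infty$, then $\tau\to0$, then $t\to0$ along a sequence. We get $\liminf_Tg_T(x)\geq P(N)$. Since the $g_T$ are uniformly bounded, it remains to show that
\begin{align*}
c:=\limsup_{T\to\infty}\E\int_{[0,1]^n}g_T\leq P(N).
\end{align*}

Take a sequence realizing $c$ along which $g_T$ converges weakly for the norm $\|\cdot\|_*$. By \eqref{slow} the limit does not depend on $x$, so by ergodicity it is the constant $c$. By Mazur's lemma, some finite convex combination satisfies $\|\sum\mu_ig_{T_i}-c\|_*<\tau$. Fix $t$ so small that $G'=|\sum\mu_ig_{T_i,t}-c|$ also has norm less than $\tau$. By concavity, the bounded function $\chi=\sum\mu_i\chi_{T_i,t}$ satisfies $F_t(N+D^2\chi,x)\geq c-G'$, and so
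\begin{align*}
\M^+(D^2(\chi-\hat\chi))\geq c-c_t-G'.
\end{align*}
If $c>c_t$, apply the ABP estimate to $\chi-\hat\chi-(c-c_t)|x|^2/(2n\Lambda)$ in $B_R$ and let $R\to\infty$. The ergodic theorem gives $c-c_t\leq C\tau$. Thus $c\leq P(N)+C\tau$, and $\tau$ is arbitrary.
\end{proof}

Let $\mathcal G$ be the countable family of fields $G$ obtained for rational $N$ and $\eta$. Call a sequence $(\omega^k,R_k)$ with $R_k\to\infty$ \emph{regular} if each $\omega^k$ lies in the set of full measure where Lemma \ref{barrier} holds for these data, and
\begin{align*}
\fint_{B_{LR_k}}G(x,\omega^k)^n\,dx\to\|G\|_*^n\qquad\text{for all }G\in\mathcal G,\ L\in\mathbb N.
\end{align*}
By the ergodic theorem, for almost every $\omega$ all sequences $(\omega,R_k)$ are regular. If the $R_k$ are deterministic and the $\omega^k$ are random with law $\PP$, the averages converge in probability, so a deterministic subsequence is almost surely regular.

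\begin{prop}\label{blow}
Let $(\omega^k,R_k)$ be regular, let $D$ be open, and let $u_k$ be solutions for $\omega^k$ in $R_kD$. Suppose that, for some $s_k>0$,
\begin{align*}
H_k(x):=s_k^{-1}\big(u_k(R_kx)-\phi(R_kx,\omega^k)\big)\to H(x)\quad\text{locally uniformly in }D.
\end{align*}
Then $A:D^2H\geq0$ in $D$ in the viscosity sense, for every $A\in\A$.
\end{prop}

\begin{proof}
Otherwise there are a quadratic polynomial $q$, whose Hessian $N$ is rational and satisfies $A:N<0$, and a ball $B$ with $\bar B\subset D$, such that $\max_{\bar B}(H-q)>\max_{\partial B}(H-q)$. Note that $P(N)<0$. Put $t_k=s_k/R_k^2$, so that $F_{t_k}(D^2H_k(x),R_kx)=0$ in the environment $\omega^k$. Let $\chi_k$ be given by Lemma \ref{barrier} for $N$, a rational $\eta$ and $t_k$. Then $w_k=H_k-q-R_k^{-2}\chi_k(R_k\cdot)$ converges uniformly to $H-q$ on $\bar B$, and
\begin{align*}
\M^+(D^2w_k)\geq-G(R_kx,\omega^k).
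\end{align*}
The ABP estimate gives $\max_{\bar B}(H-q)\leq\max_{\partial B}(H-q)+C_B\eta$. This is a contradiction for small $\eta$.
\end{proof}

\medskip

For the rest of this section, $0$ is a corner. We fix
\begin{align*}
b\in(2-\alpha,2),\qquad\delta=\beta/20,\qquad p>2n/\delta .
\end{align*}
The stationary corrector will be a limit of local approximations. A \emph{local field of range} $\rho\geq\rho_0$ is a continuous stationary field $\xi$ such that $\xi(x)$ depends only on the sites within distance $\rho$ of $x$, and $\sup_B|\xi|\in L^p(\PP)$ for every ball $B$. The first example is $\xi=0$. \emph{All constants below are independent of $\xi$ and $\rho$.}

Given $\xi$, put $\psi=\phi-\xi$. For a ball $B$, let $v_B+\xi$ be the solution in $B$ with boundary values $\xi$, and put $W(B)=\sup_B|v_B|$. Thus $v_B$ depends only on the sites within distance $\rho$ of $B$. Since $\psi-v_B\in S(B)$, and $v_{B'}-v_B\in S(B)$ for $B\subset B'$, the maximum principle gives, for every affine $l$,
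\begin{align}\label{basic}
\sup_B|\psi-l-v_B|\leq\sup_B|\psi-l|,\qquad W(B)\leq2[\psi]_B,\qquad W(B)\leq2W(B').
\end{align}
The H\"older estimate then gives
\begin{align}\label{holder}
\osc_{B_{\mu R}(x)}(\psi-l)\leq C\mu^\beta\sup_{B_R(x)}|\psi-l|+2W(B_R(x)),\qquad0<\mu\leq1.
\end{align}

\begin{lemm}\label{glue}
If each ball $B_{2d}(x)$ with $x\in\bar B_R$ lies in one of the balls $B^1,\dots,B^J$, then $W(B_R)\leq C(R/d)\max_jW(B^j)$.
\end{lemm}

\begin{proof}
Let $w=\max_jW(B^j)$. Let $V$ be the positive part of $v_{B_R}$, extended by zero, and let $m=\max V$. If $B_{2d}(x)\subset B^j$, then $U=(v_{B_R}-v_{B^j}-w)_+$, extended by zero outside $B_R$, is a viscosity solution of $\M^+(D^2U)\geq0$ in $B_{2d}(x)$, and $V-2w\leq U\leq V$. Theorem B(2), applied to $m-U$, gives a point $x'$ with
\begin{align*}
x_1'\geq x_1+d/2,\qquad m-V(x')\leq C(m-V(x)+2w).
\end{align*}
Start at a maximum point of $V$. After at most $4R/d+1$ steps we have left $B_R$, and there $V=0$. Hence $m\leq C(R/d)w$. The negative part is treated in the same way.
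\end{proof}

The next proposition is the only place where the corner is used directly.

\begin{prop}\label{resample}
Let $\omega,\omega'$ be random environments, each with law $\PP$, which agree at all sites outside $B_{R-\rho}(z)$, where $z\in\Z^n$ and $R>\rho$. Almost surely there is a unique affine function $l$ such that
\begin{align*}
h=h(\omega,\omega'):=\psi(\cdot,\omega)-\psi(\cdot,\omega')-l
\end{align*}
decays faster than any power at infinity. Moreover:

(a) $h$ has a zero on every sphere $\partial B_t(z)$ with $t>R$;

(b) $\sup|h|\leq C\big(W(B_{4R}(z))(\omega)+[\psi(\cdot,\omega')]_{B_{4R}(z)}\big)$;

(c) $|h(x)|\leq C(R/|x-z|)^\beta\sup|h|$;

(d) for every $\tau>0$ there is $R_0$, independent of $\xi$, $z$ and the joint law of $(\omega,\omega')$, such that for $R\geq R_0$, with probability at least $1-\tau$,
\begin{align*}
|h|\leq\tau\sup|h|\quad\text{outside }B_{2R}(z).
\end{align*}
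\end{prop}

In (c) it may be necessary to decrease $\beta=\beta(n,\lambda,\Lambda)$. We assume that this was done before choosing $\delta$.

\begin{proof}
We may take $z=0$. Outside $B_R$ the two environments have the same $F$ and the same $\xi$. There $g=\psi(\cdot,\omega)-\psi(\cdot,\omega')$ equals $\phi(\cdot,\omega)-\phi(\cdot,\omega')$ and belongs to $S$. Each of the two correctors, plus any affine function, is a solution there for the other environment. Proposition \ref{blow} therefore applies to blow-downs of both $g$ and $-g$. Along sequences which are regular for both environments, every limit $H$ satisfies
\begin{align}\label{all}
A:D^2H=0\qquad\text{for all }A\in\A.
\end{align}

Let $R_i=2^{i+2}R$ and $D_i=\{R_i/2\leq|x|\leq2R_i\}$, and let the affine function $l_i$ attain $e_i=[g]_{D_i}$. By Lemma \ref{exist}, $e_i=o(2^{bi})$. Comparing on $D_i\cap D_{i+1}$ gives
\begin{align}\label{affine}
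|l_{i+1}(x)-l_i(x)|\leq C(e_i+e_{i+1})(1+|x|/R_i).
\end{align}
Fix $m>0$, and suppose that $(e_i)$ has infinitely many $(-m,b)$-peaks $j$. By \eqref{affine} and $b>1$, the functions $H_j(x)=(g-l_j)(R_jx)/e_j$ satisfy
\begin{align*}
|H_j(x)|\leq C(|x|^{-m}+|x|^b)\qquad\text{for }|x|\geq2^{-j}.
\end{align*}
By the H\"older estimate, a subsequence converges locally uniformly in $\R^n\setminus\{0\}$. The limit $H$ has $[H]_{\{1/2\leq|x|\leq2\}}=1$ and satisfies \eqref{all}. This contradicts Lemma \ref{two}(1). By Lemma \ref{peak}, $e_i=O(2^{-mi})$ for every $m$. By \eqref{affine}, the $l_i$ converge to an affine function $l$ with the required property.

(a) Otherwise we may assume that $h>0$ on $\partial B_t$. For large $m$ we have $\M^-(D^2|x|^{-m})\geq0$. The maximum principle then gives $h\geq c|x|^{-m}$ outside $B_t$, which is impossible.

(b) Let $w$ be the sum in parentheses. In $B_{4R}$, the function $h$ is within $w$ of a function $g_1\in S(B_{4R})$, namely $\psi-v_{B_{4R}}$ in the environment $\omega$, minus a suitable affine function. By the maximum principle, $m=\sup|h|$ is attained at some $x_0\in\bar B_R$, say with $h(x_0)=m$. Then $m+w-g_1$ is nonnegative in $B_{4R}$ and at most $2w$ at $x_0$. The Harnack inequality gives $h\geq m-Cw$ on $\bar B_{2R}$. By (a), $m\leq Cw$.

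(c) For $t\geq R$, let $m(t)=\sup_{|x|\geq t}|h|=\max_{|x|=t}|h|$. The functions $m(t)\pm h$ are nonnegative outside $B_t$, and by (a) they equal $m(t)$ somewhere on $\partial B_{2t}$. A Harnack chain along this sphere gives $m(2t)\leq(1-c)m(t)$, with $c=c(n,\lambda,\Lambda)>0$.

(d) Otherwise take a sequence of counterexamples with $R\to\infty$. Pass to a subsequence which is almost surely regular for both environments, and fix such an outcome. Discarding the terms with $h\equiv0$, consider the functions $h(R\,\cdot)/\sup|h|$. They are precompact on compact subsets of $\{|x|>1\}$. Any limit is bounded and satisfies \eqref{all}, so it is constant by Lemma \ref{two}(2), and the constant is zero by (a). Hence $m(2R)/\sup|h|\to0$ almost surely, a contradiction.
\end{proof}

We next show that $\psi$ grows very slowly beyond the scale $\rho$.

\begin{prop}\label{growth}
The quantity $\|[\psi]_{B_\rho}\|_p$ is finite, and
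\begin{align*}
\big\|[\psi]_{B_r(x)}\big\|_p\leq C(r/\rho)^\delta\big\|[\psi]_{B_\rho}\big\|_p,\qquad r\geq\rho,\ x\in\R^n .
\end{align*}
\end{prop}

\begin{proof}
Put $\mathcal S(r)=\|W(B_r)\|_p+\|[\psi]_{B_r}\|_\nu$. By Theorem A, Lemma \ref{exist} and $\|\sup_{B_r}|\xi|\|_p=O(r^{n/p})$, we have $\mathcal S(r)=o(r^b)$.

\medskip

{\it Claim}: There is $j_*$, independent of $\xi$ and $\rho$, such that the sequence $\mathcal S(2^i\rho)$ has no $(\delta,b)$-peak larger than $j_*$.

\medskip

Suppose not. Then there is a sequence of local fields with peaks at radii $r$ such that $r/\rho\to\infty$. We omit the index, take all limits along this sequence, and write $s=\mathcal S(r)$. For each fixed $t>0$ we eventually have, for all $x$,
\begin{align}\label{atpeak}
\|W(B_{tr}(x))\|_p+\|[\psi]_{B_{tr}(x)}\|_\nu\leq C\max(t^\delta,t^b)\,s .
\end{align}
We will show that $\mathcal S(r)=o(s)$. Let $\tilde\omega$ be an independent copy of $\omega$.

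{\it Step 1. Fix $K\geq1$, and let $\omega'$ equal $\tilde\omega$ in $B_{Kr}$ and $\omega$ elsewhere. Then $\sup|h(\omega,\omega')|/s\to0$ in probability.}

Fix a small $\eta>0$. A grid of cubes of diameter $\eta r/2$ divides the sites of $B_{Kr}$ into sets $I_1,\dots,I_J$, with $J\leq C(K/\eta)^n$. Pick $z_j\in I_j$. Let $\omega^j$ equal $\tilde\omega$ on $I_1\cup\dots\cup I_j$ and $\omega$ elsewhere. Put $h_j=h(\omega^{j-1},\omega^j)$ and $m=\max_j\sup|h_j|$. Proposition \ref{resample} applies to $h_j$ with $R=\eta r$.

By (d), with probability tending to one, $|h_j|\leq m/J$ outside $B_{2\eta r}(z_j)$ for every $j$. These balls have bounded overlap, so on this event
\begin{align*}
|h(\omega,\omega^j)|=|h_1+\dots+h_j|\leq C(n)\,m\qquad\text{for all }j.
\end{align*}
In particular $[\psi(\cdot,\omega^j)]_{B_{2Kr}}\leq[\psi(\cdot,\omega)]_{B_{2Kr}}+Cm$. Let $V$ be the largest of the numbers $W(B_{\sqrt\eta\,r}(z_j))$, evaluated at $\omega^{j-1}$ and at $\omega^j$. By (b), \eqref{basic} and \eqref{holder},
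\begin{align*}
m\leq CV+C\eta^{\beta/2}\big([\psi(\cdot,\omega)]_{B_{2Kr}}+m\big).
\end{align*}
For small $\eta$ the last term is absorbed, and
\begin{align*}
\sup|h(\omega,\omega')|\leq CV+C\eta^{\beta/2}[\psi(\cdot,\omega)]_{B_{2Kr}} .
\end{align*}
By \eqref{atpeak}, $\|V\|_p\leq C(K/\eta)^{n/p}\eta^{\delta/2}s$, and the variables $[\psi]_{B_{2Kr}}/s$ are tight. Since $n/p<\delta/2$, Step 1 follows on letting $\eta\to0$.

{\it Step 2. For every $L$, $[\psi]_{B_{Lr}}/s\to0$ in probability.}

Let $K\geq16L$. The function $g=\psi(\cdot,\omega')-\psi(\cdot,\tilde\omega)$ belongs to $S(B_{Kr/2})$. By Theorem C and \eqref{atpeak}, there is a deterministic $z\in\Z^n$ with $\|[g]_{B_{Lr}(z)}\|_\nu\leq CL^2K^{b-2}s$. Now
\begin{align*}
[\psi(\cdot,\omega)-\psi(\cdot,\tilde\omega)]_{B_{Lr}(z)}\leq\sup|h(\omega,\omega')|+[g]_{B_{Lr}(z)},
\end{align*}
and the law of the left side does not depend on $z$. Since $K$ is arbitrary, Step 1 gives
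\begin{align}\label{copy}
[\psi(\cdot,\omega)-\psi(\cdot,\tilde\omega)]_{B_{Lr}}/s\to0\quad\text{in probability}.
\end{align}

Let $\Psi(x)=(\psi-l)(rx)/s$, where the affine function $l$ makes $\Psi$ vanish at $0$ and at the coordinate unit vectors. By \eqref{atpeak}, $\sup_{B_{L+1}}|\Psi|$ is tight. Cover $B_L$ by $C(L/\eta)^n$ balls of radius $\eta$ and use \eqref{holder} with $R=\sqrt\eta\,r$. The modulus of continuity of $\Psi$ in $B_L$ at distance $\eta$ is then at most $C\eta^{\beta/2}\sup_{B_{L+1}}|\Psi|$, plus a term whose $L^p$ norm is eventually at most $C(L/\eta)^{n/p}\eta^{\delta/2}$. So the laws of $\Psi$ are tight in $C(\R^n)$.

Let $\Psi_\infty$ be a limit in law. By \eqref{copy} it equals an independent copy of itself, so it is deterministic. By stationarity, $\Psi_\infty(\cdot+y)-\Psi_\infty$ is affine for every $y\in\R^n$. Hence $\Psi_\infty$ is a polynomial of degree at most two. By \eqref{atpeak}, $[\Psi_\infty]_{B_L}\leq CL^b$ for $L\geq1$. Therefore $\Psi_\infty=0$.

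{\it Step 3. $\|W(B_r)\|_p=o(s)$.}

Fix $\eta<1/20$. Choose at most $C\eta^{-n}$ balls $B^j=B_{3\eta r}(z_j)$, with $z_j\in\Z^n\cap B_{(1+\eta)r}$, to which Lemma \ref{glue} applies with $d=\eta r$. Thus $W(B_r)\leq C_\eta\max_jW(B^j)$. Now let $\omega^j$ be obtained from $\omega$ by resampling only the sites within distance $\rho$ of $B^j$, and put $Z_j=[\psi(\cdot,\omega^j)]_{B_{2r}}$. Then $Z_j$ is independent of $W(B^j)$. By \eqref{basic} and Proposition \ref{resample}(b) with $R=4\eta r$,
\begin{align*}
W(B_r)\leq2[\psi]_{B_r}\leq CW(B_{16\eta r}(z_j))+CZ_j\qquad\text{for every }j.
\end{align*}
Use this for the index $j$ which maximizes $W(B^j)$. We obtain
\begin{align*}
W(B_r)\leq C\max_jW(B_{16\eta r}(z_j))+\sum_j\min\big(C_\eta W(B^j),CZ_j\big).
\end{align*}
The first term has $L^p$ norm at most $C\eta^{\delta-n/p}s$. By independence, for every $\tau>0$ each term of the sum has $L^p$ norm at most $C\tau s+C_\eta s\,\PP(Z_j>\tau s)^{1/p}$. By Step 2 the sum is $o(s)$ in $L^p$. Now let $\eta\to0$.

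{\it Step 4. $\|[\psi]_{B_r}\|_\nu=o(s)$.}

Apply Theorem C to $\psi-v_{B_{Kr}}$, and use stationarity as in Step 2. For large $K$ this gives
\begin{align*}
\E[\psi]_{B_r}^\nu\leq\E W(B_{Kr})^\nu+C(K^{b-2}s)^\nu .
\end{align*}
The variables $W(B_{Kr})/s$ are bounded in $L^p$, and they tend to zero in probability by Step 2. So the first term is $o(s^\nu)$. Now let $K\to\infty$.

\medskip

Steps 3 and 4 contradict $s=\mathcal S(r)>0$, and the claim is proved. By Lemma \ref{peak},
\begin{align}\label{Sbound}
\mathcal S(r)\leq C(r/\rho)^\delta\mathcal S(2^{j_*}\rho),\qquad r\geq\rho .
\end{align}
In particular $[\psi]_{B_r}=O(r^{2\delta})$ almost surely. For a small fixed $\mu$, \eqref{holder} gives $[\psi]_{B_{\mu R}}\leq\mu^{\beta/2}[\psi]_{B_R}+2W(B_R)$. Since $2\delta<\beta/2$, iteration yields
\begin{align*}
[\psi]_{B_r}\leq2\sum_{i\geq0}\mu^{i\beta/2}W(B_{\mu^{-i-1}r}).
\end{align*}
Hence $\|[\psi]_{B_r}\|_p$ is bounded by a constant times the right side of \eqref{Sbound}, and is finite. Finally, cover $B_{2^{j_*}\rho}$ by a bounded number of well overlapping balls $B_\rho(z)$, $z\in\Z^n$, and compare the affine approximations on the overlaps. This gives $\mathcal S(2^{j_*}\rho)\leq C\|[\psi]_{B_\rho}\|_p$.
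\end{proof}

We can now improve any local approximation of $\phi$.

\begin{lemm}\label{improve}
There are $K$ and $\rho_1$ with the following property. Let $\xi$ be a local field of range $\rho\geq\rho_1$, and put $s=\|[\phi-\xi]_{B_\rho}\|_p$. Then there is a local field $\xi'$ of range $\rho'=2K^2\rho$ such that
\begin{align*}
\big\|[\phi-\xi']_{B_{\rho'}}\big\|_p\leq s/2,\qquad\big\|\sup_{B_{\rho'}}|\xi'-\xi|\big\|_p\leq C_Ks .
\end{align*}
\end{lemm}

\begin{proof}
Let $K$ be large, $r=K^2\rho$ and $B^*=B_{K^3\rho}$. Constants $C$ do not depend on $K$. The symbol $o(s)$ refers to $\rho\to\infty$ with $K$ fixed, uniformly in $\xi$.

For a function $f$, let $\Pi f$ be $\zeta_{K\rho}*f$ minus its affine interpolant at $0$ and at $r$ times the coordinate unit vectors. Then
\begin{align}\label{Pi}
|\Pi f|+K\rho|\nabla\Pi f|\leq C[f]_{B_{3r}}\quad\text{in }B_{2r}.
\end{align}
Fix $x\in B_{2r}$. The value $\Pi f(x)$ is the integral of $f$ against a kernel which is bounded by $C(K\rho)^{-n}$ and supported in $n+2$ balls of radius $K\rho$. Put $X=\Pi\psi(x)$ and $X_0=\Pi v_{B^*}(x)$. The H\"older estimate for $\psi-v_{B^*}$ and Proposition \ref{growth} give
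\begin{align}\label{XX0}
\|X-X_0\|_p\leq CK^{3\delta-\beta}s .
\end{align}

{\it Step 1. $X_0=X'+X''$, where $\|X'\|_p\leq CK^{3\delta-\beta}s$ and $\|X''\|_1=o(s)$.}

A grid of cubes of diameter $\rho/2$ divides the sites within distance $\rho$ of $B^*$ into sets $I_1,\dots,I_J$, with $J\leq CK^{3n}$. Pick $z_j\in I_j$, and let $\mathcal F_j$ be generated by the values of $\omega$ on $I_1\cup\dots\cup I_j$. Let $\omega^j$ be obtained from $\omega$ by resampling $I_j$ only, and put $h_j=h(\omega,\omega^j)$. Since $X_0$ is $\mathcal F_J$-measurable and $X(\omega)-X(\omega^j)=\Pi h_j(x)$,
\begin{align*}
X_0=\E[X_0-X|\mathcal F_J]+\E X+\sum_j\E[\Pi h_j(x)|\mathcal F_j].
\end{align*}
The first term is controlled by \eqref{XX0}, and $|\E X|\leq Cs/K$ by \eqref{mean}.

By Proposition \ref{resample}(b) with $R=2\rho$ and Proposition \ref{growth}, $\|\sup|h_j|\|_p\leq Cs$. Let $\Delta_j=\Pi(1_{B_{4\rho}(z_j)}h_j)(x)$. By (d) and H\"older's inequality, $\|\Pi h_j(x)-\Delta_j\|_1=o(s)$. These differences make up $X''$.

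We have $\|\Delta_j\|_p\leq CK^{-n}s$, and $\Delta_j=0$ for all but $CK^n$ indices. Exchanging the old and new variables on $I_j$ changes the sign of $\Delta_j$. Hence the $\E[\Delta_j|\mathcal F_j]$ are martingale differences. By Burkholder's inequality their sum has $L^p$ norm at most $CK^{-n/2}s$. Since $\beta<1\leq n/2$, Step 1 follows.

{\it Step 2. $\|X\|_p\leq CK^{3\delta-\beta}s$ if $\rho\geq\rho_1(K)$.}

Choose at most $CK^{3n}$ balls $B^i=B_{3\rho}(y_i)$, with $y_i\in\Z^n$ within distance $\rho$ of $B^*$, to which Lemma \ref{glue} applies for $B^*$ with $d=\rho$. For $t>1$ let $\mathcal E=\{\max_iW(B^i)>ts\}$.

Outside $\mathcal E$ we have $|X_0|\leq C_Kts$, and so $|X_0|\leq|X'|+\min(|X''|,C_Kts)$. For fixed $t$, the last term is $o(s)$ in $L^p$.

To treat $\mathcal E$, let $\hat\omega^i$ be obtained from $\omega$ by resampling the sites within distance $\rho$ of $B^i$. Put $h=h(\omega,\hat\omega^i)$ and $Z_i=[\psi(\cdot,\hat\omega^i)]_{2B^*}$. By Proposition \ref{resample}(c) with $R=6\rho$, we have $|\Pi h(x)|\leq CK^{-\beta}\sup|h|$. By (b) and \eqref{Pi}, for every $i$,
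\begin{align*}
|X|\leq CK^{-\beta}W(B_{24\rho}(y_i))+CZ_i .
\end{align*}
Therefore
\begin{align*}
|X|1_{\mathcal E}\leq CK^{-\beta}\max_iW(B_{24\rho}(y_i))+C\sum_iZ_i1_{\{W(B^i)>ts\}} .
\end{align*}
Since $Z_i$ is independent of $W(B^i)$, Proposition \ref{growth} and Markov's inequality give
\begin{align*}
\|X1_{\mathcal E}\|_p\leq CK^{3n/p-\beta}s+C_Ks/t .
\end{align*}
Choose $t$ large and then $\rho$ large. Together with \eqref{XX0}, this proves Step 2.

{\it Step 3. Construction of $\xi'$.}

Apply Step 2 at the $CK^{2n}$ points of a $\rho$-net in $B_{2r}$, and use the gradient bound in \eqref{Pi} between them. Since $2n/p<\delta$,
\begin{align}\label{avg}
\big\|[\zeta_{K\rho}*\psi]_{B_{2r}}\big\|_p\leq CK^{4\delta-\beta}s .
\end{align}
Define
\begin{align*}
\xi'(x)=\xi(x)+\big(v_{B_r(x)}-\zeta_{K\rho}*v_{B_r(x)}\big)(x).
\end{align*}
This field is stationary and depends only on the sites within distance $r+\rho\leq2r=\rho'$. It is continuous, by the stability of the Dirichlet problem. By \eqref{basic}, $|\xi'-\xi|\leq4[\psi]_{B_{3r}}$ in $B_{2r}$, which gives the second estimate of the lemma. With $g_x=\psi-v_{B_r(x)}\in S(B_r(x))$, we have
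\begin{align*}
(\phi-\xi')(x)=(\zeta_{K\rho}*\psi)(x)+(g_x-\zeta_{K\rho}*g_x)(x).
\end{align*}
By the H\"older estimate, the last term is at most $CK^{-\beta}[\psi]_{B_{3r}}$ in absolute value for $x\in B_{2r}$. By \eqref{avg}, $\|[\phi-\xi']_{B_{2r}}\|_p\leq CK^{4\delta-\beta}s$. This is at most $s/2$ for large $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{corner}]
Start from $\xi_0=0$, regarded as a local field of range $\rho_1$. The corresponding $s$ is finite by Proposition \ref{growth}. Iterating Lemma \ref{improve} gives stationary fields $\xi_i$ and radii $R_i\to\infty$ with
\begin{align*}
\big\|[\phi-\xi_i]_{B_{R_i}}\big\|_p+\big\|\sup_{B_{R_i}}|\xi_{i+1}-\xi_i|\big\|_p\leq C2^{-i}s .
\end{align*}
So the $\xi_i$ converge to a stationary field $\xi_\infty$, with $\sup_B|\xi_\infty|\in L^p$ for every ball $B$, and $\phi-\xi_\infty$ is affine. Thus $\xi_\infty$ is a stationary corrector.

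Any two stationary correctors with this integrability are almost surely $O(|x|^{\beta/2})$, by the Borel-Cantelli lemma. Their difference belongs to $S(\R^n)$. It is constant in $x$ by the H\"older estimate, and deterministic by ergodicity. This proves uniqueness. Since $p$ can be arbitrarily large, all moments are finite.
\end{proof}

\section{Proof of Theorem \ref{rate}}

In this section $\xi=0$, so that $v_B=v_B^0$. By \eqref{basic} it is enough to estimate $[\phi]_{B_r}$. If $0$ is a corner, Theorem \ref{corner} and a covering by unit cubes give $\|[\phi]_{B_r}\|_p\leq Cr^{n/p}$ for every $p$, which proves the assertion.

Assume from now on that $0$ is not a corner. Then $\A$ consists of positive multiples of one matrix $A$. Put $\mathcal L=A:D^2$. Call a ball $B$ of radius $r$ \emph{good} if $\sup|v_B^N|\leq r^{2-\alpha}$ for all $|N|\leq1$. The maximum principle gives $|v_B^N-v_B^{N'}|\leq Cr^2|N-N'|$. Applying Theorem A on a net of matrices, we see that $B$ is good with probability at least $1-Ce^{-cr}$.

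\begin{lemm}\label{harmonic}
For $b<2$ and $\tau>0$ there is $r_0$ with the following property. Let $B=B_r(x)$ be good, with $r\geq r_0$, and let $u\in C(\bar B)$ be a solution in $B$ with $[u]_B\leq r^b$. Then there is $w$ with $\mathcal Lw=0$ and $|u-v_B-w|\leq\tau[u]_B$ in $B_{r/2}(x)$.
\end{lemm}

\begin{proof}
Take a sequence of counterexamples $u_k$ in balls of radii $r_k\to\infty$. Translate the balls to the origin, and write $v_k^N$ for the solutions of their cell problems. Subtract affine functions so that $\sup|u_k|=[u_k]_{B_{r_k}}=:s_k>0$. The functions $H_k=s_k^{-1}(u_k-v_k^0)(r_k\cdot)$ belong to $S(B_1)$ and are bounded by one. A subsequence converges locally uniformly to some $H$. It suffices to show that $\mathcal LH=0$.

Suppose that $H-q$ has a strict local minimum, where $q$ is a quadratic polynomial whose Hessian $N$ satisfies $A:N>0$. Then $P(N)>0$, so we can fix $t>0$ with $|tN|\leq1$ and $\bar F(tN)>0$. Let $A_k(x)$ be a supergradient of $F(\cdot,r_kx)$ at $D^2u_k(r_kx)$, and put
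\begin{align*}
q_k=q+(tr_k^2)^{-1}(v_k^{tN}-u_k)(r_k\cdot).
\end{align*}
By concavity, $A_k:D^2H_k\leq0$ and $A_k:D^2q_k\geq\bar F(tN)/t>0$. So $H_k-q_k$ has no local minimum. But $q_k\to q$ uniformly, a contradiction. Thus $\mathcal LH\leq0$. Exchanging the roles of $u_k$ and $v_k^0$ gives $\mathcal LH\geq0$.
\end{proof}

\begin{lemm}\label{moments}
For $b\in(2-\alpha,2)$ and $p<\infty$, we have $\|[\phi]_{B_r}\|_p\leq Cr^b$ for $r\geq1$.
\end{lemm}

\begin{proof}
Let $\mu\leq1/4$. Suppose that $r$ is large, $B_r$ is good and $[\phi]_{B_r}\leq r^b$. Lemma \ref{harmonic} with $\tau=\mu^2$ and interior estimates for $w$ give
\begin{align*}
[\phi]_{B_{\mu r}}\leq C\mu^2r^b+r^{2-\alpha}\leq(\mu r)^b,
\end{align*}
once $\mu$ is fixed small and $r\geq r_1$. Let $r_*\geq r_1$ be the least power of $1/\mu$ such that $B_r$ is good for all larger powers $r$. It has finite moments of all orders. By Lemma \ref{exist}, almost surely $[\phi]_{B_r}\leq r^b$ for all large $r$. By downward induction this holds for all powers $r\geq r_*$. Hence $[\phi]_{B_r}\leq C\max(r,r_*)^b$ for all $r$.
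\end{proof}

\begin{proof}[Proof of Theorem \ref{rate}]
We may assume that $\delta<1$ and $p>n/\delta$. Put $a=2-\kappa+\delta$, and fix $b\in(2-\alpha,2)$ with $b>a$. Apply Lemma \ref{moments} with an exponent smaller than $b$. It shows that $e_i=\|[\phi]_{B_{2^i}}\|_p$ is $o(2^{bi})$, and that $\PP([\phi]_{B_r(x)}>r^b)$ decays faster than any power of $r$. By Lemma \ref{peak}, it is enough to prove that $(e_i)$ has only finitely many $(a,b)$-peaks.

Suppose that there are peaks at radii $r\to\infty$, and put $s=\|[\phi]_{B_r}\|_p$. Then $s$ is bounded away from zero, and for fixed $t>0$ we eventually have
\begin{align*}
\|[\phi]_{B_{tr}(x)}\|_p\leq C\max(t^a,t^b)\,s .
\end{align*}
Fix $K$ large and $\eta$ small, and put $d=\eta r$. Define
\begin{align*}
Y=(\mathcal L\zeta_d)*\phi,\qquad X(x)=\big((\mathcal L\zeta_d)*v_{B_{2d}(x)}\big)(x).
\end{align*}
At a point $x$, both are bounded by $Cd^{-2}[\phi]_{B_{2d}(x)}$, so their $L^p$ norms are at most $Cd^{-2}\eta^as$. The hypotheses of Lemma \ref{harmonic} hold for $\phi$ in $B_{2d}(x)$, outside an event whose probability decays faster than any power. Hence $\|Y(x)-X(x)\|_p=o(s/r^2)$, uniformly in $x$. By \eqref{mean}, $|\E Y|\leq Cd^{-3}=o(s/r^2)$.

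Let $U$ solve $\mathcal LU=Y$ in $B_{Kr}$ with zero boundary values, and let $\Gamma\geq0$ be the Green's function of this problem. Divide space into cubes $Q$ of side $d$. The usual pointwise bounds for $\Gamma$ give
\begin{align*}
\sum_Q\Big(\int_Q\Gamma(x,y)\,dy\Big)^2\leq C_Kr^4\eta^{2\kappa}|\log\eta| .
\end{align*}
The variable $X(y)$ depends only on the sites within distance $3d$ of $y$. So the variables $\int_Q\Gamma(x,y)(X-\E X)(y)\,dy$ split into $C(n)$ families, each consisting of independent centered variables. The Marcinkiewicz-Zygmund inequality yields
\begin{align*}
\|U(x)\|_p\leq C_K\eta^{a-2+\kappa}|\log\eta|^{1/2}s+o(s)=C_K\eta^\delta|\log\eta|^{1/2}s+o(s).
\end{align*}
For $x\in B_{Kr/2}$ we have
\begin{align*}
\sup_{B_d(x)}|U|&\leq C\fint_{B_{2d}(x)}|U|+Cd^2\Big(\fint_{B_{2d}(x)}|Y|^n\Big)^{1/n},\\
\sup_{B_d(x)}|\phi-\zeta_d*\phi|&\leq2[\phi]_{B_{2d}(x)} .
\end{align*}
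The function $w=\zeta_d*\phi-U$ satisfies $\mathcal Lw=0$ in $B_{Kr}$. Put $Z=\sup_{B_{Kr/2}}|\phi-w|$. Covering by $C(K/\eta)^n$ balls of radius $d$ and using $a\geq\delta$, we get
\begin{align*}
\|Z\|_p\leq C_K\eta^{\delta-n/p}|\log\eta|^{1/2}s+o(s).
\end{align*}
Interior estimates for $w$ give $[\phi]_{B_r}\leq CZ+CK^{-2}[\phi]_{B_{Kr}}$. Take $L^p$ norms, divide by $s$ and let $r\to\infty$. Then
\begin{align*}
1\leq CK^{b-2}+C_K\eta^{\delta-n/p}|\log\eta|^{1/2}.
\end{align*}
This is false if $K$ is chosen large and then $\eta$ small.
\end{proof}

\section{Proof of Theorem \ref{examples}}

\begin{proof}
(i) The level sets bound convex sets, so it suffices to exclude corners. Suppose that there is one. Let $\omega'$ be obtained by resampling $\omega_0$, and take $h=h(\omega,\omega')$ from Proposition \ref{resample} with $\xi=0$. Subtracting the equations of the two correctors gives
\begin{align*}
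A(x):D^2h=(\omega_0'-\omega_0)\zeta\quad\text{in }\R^n,
\end{align*}
with $A(x)$ uniformly elliptic and $\zeta$ as in the statement. With positive probability $\omega_0'>\omega_0$. Since $h\to0$ at infinity, the strong maximum principle then gives $h<0$ everywhere. This contradicts Proposition \ref{resample}(a).

(ii) Choose $\theta\in(0,1)$ with $\theta>2-\sigma$, and let
\begin{align*}
Q(X)=\frac{1-\theta}{n-2+\theta}\tr X+\lambda_{\min}(X).
\end{align*}
This operator is concave, uniformly elliptic and positively homogeneous. It satisfies $Q(X+tI)=Q(X)+tQ(I)$, and $Q(D^2|x|^\theta)=0$ for $x\neq0$. Let $\Phi$ be a smooth function equal to $|x|^\theta$ outside $B_{1/4}$, so that $Q(D^2\Phi)\leq C_11_{B_{1/4}}$ for some $C_1>0$. Take $\varphi\in C_c^\infty(B_{1/2})$ with $0\leq\varphi\leq1$ and $\varphi=1$ on $B_{1/4}$. Define
\begin{align*}
F(X,x,\omega)=Q(X)-\frac12\sum_z\varphi(x-z)\big(Q(X)-\omega_z\big)_+ .
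\end{align*}
Put $c_k=4^{-k}$ and $p_k=2^{-4^k}$. Let $\omega_0=c_k/2$ with probability $p_k$ for $k\geq1$, and $\omega_0=1$ otherwise. The operator $F$ is a concave function of $Q(X)$ with slope in $[\frac12,1]$, so it satisfies our assumptions. Also $F(0,x,\omega)=0$, so $\bar F(0)=0$.

Let $M_k$ be the multiple of $I$ with $\bar F(M_k)=c_k$. Then $M_k\to0$. Put $r=r_k=p_k^{-1/n}$ and $v=v^{M_k}_{B_r}$. The cell problem reads
\begin{align*}
Q(D^2v)=f+c_k-Q(M_k),\qquad f(x)=\sum_z\frac{\varphi(x-z)}{2-\varphi(x-z)}(c_k-\omega_z)_+ .
\end{align*}
Let $v_0$ be the solution for $f=0$. It is a deterministic multiple of $r^2-|x|^2$, so $Q(D^2(v-v_0))=f$.

Since $\PP(\omega_0<c_k)\leq2p_k$, with probability at least $c>0$ we have $f=0$ in $B_r$, and then $v=v_0$. With probability at least $c$, some $z\in B_{r/2}$ has $\omega_z=c_k/2$. In that case $f\geq\frac{c_k}21_{B_{1/4}(z)}$, and by comparison
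\begin{align*}
v-v_0\leq\frac{c_k}{2C_1}\big(\Phi(\cdot-z)-(r/2)^\theta\big)\quad\text{in }B_r .
\end{align*}
For large $k$ this gives $|v(z)-v_0(z)|\geq cc_kr^\theta$. Whatever the size of $v_0$, one of these two events shows that
\begin{align*}
\E\sup|v|\geq cc_kr^\theta\geq cr^\theta/\log r .
\end{align*}
Since $\theta>2-\sigma$, the proof is complete.
\end{proof}

\end{document}
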